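\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{propo}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\hQ}{\widehat Q}
\newcommand{\hP}{\widehat P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\allowdisplaybreaks

\title[Lamellar ground states for all parameters]{Lamellar ground states of the symmetric Ohta-Kawasaki functional for all values of the parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the ground states of the diffuse interface Ohta-Kawasaki functional with zero mean in space dimensions $N\leq 3$, for every interface thickness $\e$ and every strength $\lambda$ of the nonlocal term. The ground state is uniform if $\lambda\e^3\geq 1$. If $\lambda\e^3<1$, it is one-dimensional, periodic and unique up to rigid motions. Neither parameter is assumed small or large. On an arbitrary smooth domain which is large compared with the period, minimizers are close to this lamellar pattern around most points. The proof constructs a calibration from a cubic Hamilton-Jacobi subsolution and a weighted Bochner identity.
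\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Ohta-Kawasaki functional}
This paper is concerned with the global minimizers of
\begin{equation}\label{OK}
E_\e(u)=\int_\Omega\Big(\frac\e2|\nabla u|^2+\frac1\e W(u)+\frac\lambda2|\nabla v|^2\Big)dx,\qquad -\Delta v=u,\qquad \int_\Omega u\,dx=0 .
\end{equation}
Here $W(u)=\frac12(1-u^2)^2$ and $\e,\lambda>0$. The set $\Omega$ is a flat torus of dimension $N$ or a bounded smooth domain in $\R^N$; in the second case $v$ satisfies the homogeneous Neumann condition. The functional was proposed in \cite{OK} as the free energy of a diblock copolymer melt. Zero mean corresponds to symmetric molecules, whose two blocks have the same length. The $H^{-1}$ gradient flow of $E_\e$ is the Ohta-Kawasaki equation, whose sharp interface limit was studied by Le \cite{Le}.

The model was designed to explain why such melts form periodic patterns. It is a long-standing conjecture that its minimizers are essentially periodic \cite{ACO,Choksi}. For symmetric molecules one expects parallel layers, or lamellae, from the order-disorder transition all the way to the sharp interface limit. We prove this in the physical dimensions.

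\subsection{The lamellar profile}
After dividing lengths by $\e$, the problem depends only on
$$\Lambda=\lambda\e^3 .$$
For $0<\Lambda<1$ let
\begin{equation}\label{1D}
e(\Lambda)=\inf\frac1\ell\int_0^\ell\Big(\frac12U'^2+W(U)+\frac\Lambda2t^2\Big)dx,\qquad t(x)=\int_x^\ell U ,
\end{equation}
where the infimum is over $\ell>0$ and nonnegative $U\in H^1(0,\ell)$ with $U(0)=0$. It is attained (Lemma \ref{exist}). We fix a minimizer and extend it oddly about $0$ and evenly about $\ell$. This gives a $4\ell$-periodic function $U_\Lambda$ with zero mean. For $\Lambda\geq1$ we set $e(\Lambda)=\frac12$.

\subsection{Related and previous results}
In one dimension, periodicity of minimizers for small $\e$ goes back to M\"uller \cite{Muller}; see also \cite{CO,RW}. In higher dimensions, Alberti, Choksi and Otto \cite{ACO} proved that minimizers of the sharp interface functional distribute their energy uniformly, and Spadaro \cite{Spadaro} treated the diffuse functional. Lamellae were shown to minimize the sharp interface functional for weak nonlocal interaction \cite{AFM,ST} and in thin domains \cite{MS}.

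The closest work is that of Reggiani \cite{Reg}, who recently established the global minimality of lamellae for the isotropic sharp interface energy at zero composition. There $u$ takes only the values $\pm1$, which corresponds to the limit $\Lambda\to0$ in (\ref{OK}).

For other kernels, stripe formation was proved by Giuliani and Seiringer \cite{GS} on the lattice and by Daneri and Runa \cite{DR1,DR3} in the continuum. One-dimensionality of minimizers of a diffuse interface energy was obtained in \cite{DKR,DR2}, for an anisotropic functional with a rapidly decaying kernel and small parameters. Conditions for the minimality of the uniform state of (\ref{OK}) are given in \cite{IZ}. These results do not identify the nonconstant ground states of (\ref{OK}). For intermediate values of $\Lambda$ there is no limiting problem from which to perturb, and the profile is not explicit.

\subsection{Main results}
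Our first main theorem reads

\begin{theorem}\label{main}
Let $N\leq3$ and let $\Omega$ be a flat torus or a bounded smooth convex domain. Let $\e,\lambda>0$ and $\Lambda=\lambda\e^3$. Then every $u\in H^1(\Omega)$ with zero mean satisfies
\begin{equation}\label{bound}
E_\e(u)\geq\e^{-1}e(\Lambda)|\Omega| .
\end{equation}
If $\Lambda\geq1$, equality holds exactly for $u=0$. If $\Lambda<1$, equality implies that
\begin{equation}\label{lam}
u(x)=U_\Lambda(\e^{-1}\nu\cdot x+c)\qquad\text{for some }|\nu|=1,\ c\in\R .
\end{equation}
On a torus, every function (\ref{lam}) with the required periodicity gives equality.
\end{theorem}

\begin{remark}
Let $\Lambda<1$. If the side of a cubic torus is a multiple of $4\ell\e$, however large, then all minimizers are the lamellae (\ref{lam}). No other periodic structure, with any unit cell, has equally low energy per volume. The case $N=1$ shows that the optimal period and profile are unique.
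\end{remark}

On a general domain perfect lamellae need not fit. They still describe the bulk.

\begin{theorem}\label{bulk}
Let $N\leq3$, let $\Omega$ be a flat torus or any bounded smooth domain, and fix $\Lambda\in(0,1)$. Let $u^\e$ minimize (\ref{OK}) with $\lambda=\Lambda\e^{-3}$. Then $\e E_\e(u^\e)\to e(\Lambda)|\Omega|$ as $\e\to0$. Moreover, for every $R>0$ the function
$$x\mapsto\inf_{|\nu|=1,\ c\in\R}\big\|u^\e(x+\e\zeta)-U_\Lambda(\nu\cdot\zeta+c)\big\|_{C^1(\{|\zeta|<R\})},$$
defined at distance more than $\e R$ from $\partial\Omega$, tends to zero in measure.
\end{theorem}

\begin{remark}
The proof uses the quartic form of $W$ and the zero mean. The restriction $N\leq3$ enters through the factor $\frac12$ in front of $B$ in (\ref{GFA}), which becomes $\frac{N-2}{N-1}$ in dimension $N$. We make no claim for $N\geq4$ or for nonzero mean.
\end{remark}

\subsection{Ideas of the proofs}
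{\bf 1.} We write the energy density minus $e$ as a divergence plus a nonnegative term. In one dimension this amounts to finding a subsolution $S(|v'|,u)$ of a Hamilton-Jacobi equation, in the spirit of Leizarowitz and Mizel \cite{LM}. For the quartic potential there is an exact one which is cubic in $u$.

{\bf 2.} In higher dimensions $S$ leaves an error which is linear in the mean curvature of the level sets of $v$. We cancel it with the Bochner-Reilly identity \cite{Reilly}, multiplied by a weight $B(|\nabla v|,u)$. Weights depending on $|\nabla v|$ are used in regularity theory by Cianchi and Maz'ya \cite{CM}. Vector fields certifying the optimality of one-dimensional profiles were used by Jin and Kohn \cite{JK} for another functional.

{\bf 3.} The remaining quadratic form is nonnegative provided the coefficients of $S$ satisfy certain inequalities, chiefly Lemma \ref{mainlemma}. We prove these for all $\Lambda$ at once by maximum principles, using $|v'|$ as the independent variable. No numerical computation is involved.

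\medskip
The paper is organized as follows. Section \ref{cal} sets up the calibration. Section \ref{prof} studies the profile and Section \ref{sub} the subsolution. The key inequalities are proved in Section \ref{key}, and the calibration is constructed in Section \ref{constr}. Theorems \ref{main} and \ref{bulk} are proved in Sections \ref{pf1} and \ref{pf2}.

{\it Note on notation.} From now on we rescale so that $\e=1$ and $\Lambda=\lambda$. Until Section \ref{pf1} we assume $0<\lambda<1$. We write $e=e(\lambda)$, $U=U_\lambda$, and $E=E_1$. For a function $k(t)$ we put $\widehat k=k-tk'$.

\section{A calibration inequality}\label{cal}

The function $t(x)$ in (\ref{1D}) decreases strictly from $t_0=t(0)$ to $0$ (Lemma \ref{exist}). Hence we may regard $y=U^2$ and $q=U'$ as functions of $t\in[0,t_0]$.

Given functions $S(t,u)$ and $B(t,u)$, define
\begin{equation}\label{GFA}
\begin{gathered}
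G=W(u)+\tfrac\lambda2t^2-e+uS_t-\tfrac12S_u^2,\\
F=uB_t-(S-tS_t)-S_uB_u,\qquad A=tB_t-\tfrac12B-\tfrac12B_u^2 .
\end{gathered}
\end{equation}

\begin{propo}\label{calib}
There are continuous functions $S,B$ on $[0,\infty)\times\R$ with the following properties.
\begin{itemize}
\item[(C1)] They are $C^1$ on each of finitely many closed, possibly unbounded, rectangles covering the half plane. We have $|S|+|B|\leq Ct$, and $S/t$, $B/t^2$ are Lipschitz for small $t$.
\item[(C2)] For $t>0$ we have $B>0$, $A>0$, and $G+FH+AH^2\geq0$ for all $H\in\R$. Equality implies $H=0$, $t\leq t_0$, $u^2=y(t)$ and $S_u=q(t)$.
\item[(C3)] For $(t,u)$ near $(0,0)$ and all $H$, we have $G+FH+AH^2\geq c>0$.
\end{itemize}
On the edges, (C2) holds with the derivatives taken from any adjacent rectangle.
\end{propo}

The proof occupies Sections \ref{prof}--\ref{constr}. We first explain how the proposition is used.

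Let $u,v$ be smooth on an open subset of $\R^3$ with $-\Delta v=u$. Lower dimensions are included by adding dummy variables. Put $t=|\nabla v|$, $M=D^2v$ and
\begin{equation}\label{X}
X=\frac{S(t,u)}t\nabla v+\frac{B(t,u)}{t^2}\big((\tr M)\nabla v-M\nabla v\big).
\end{equation}
This field is locally Lipschitz. Where $t>0$, let $n=\nabla v/t$ and $H=\dv n$. Write $Mn=\alpha n+\gamma$ with $\gamma\perp n$. The block of $M$ on $n^\perp$ has trace $tH=-u-\alpha$. Let $M^\circ$ be its trace-free part.

\begin{lemma}\label{ident}
Almost everywhere,
\begin{equation}\label{id}
\tfrac12|\nabla u|^2+W(u)+\tfrac\lambda2|\nabla v|^2-e=\dv X+\cD,\qquad \cD\geq0 .
\end{equation}
Here $\cD=\frac12-e>0$ where $t=0$, and where $t>0$,
$$\cD=\frac12\Big|\nabla u-(S_u+B_uH)n+\frac{B_u}t\gamma\Big|^2+G+FH+AH^2+\Big(A+\frac B2\Big)\frac{|\gamma|^2}{t^2}+\frac B{t^2}|M^\circ|^2 .$$
Suppose in addition that $u,v$ are real analytic on a connected open set, that $\nabla v\not\equiv0$, and that $\cD=0$ a.e.\ on $\{t>0\}$. Then $u=U(\nu\cdot x+c)$ for some $|\nu|=1$ and $c\in\R$.
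\end{lemma}

\begin{proof}
Almost everywhere on $\{t=0\}$, the quantities $M$, $u$, $\nabla u$ and $\dv X$ vanish. Also $e<\frac12$ by Lemma \ref{exist}. On $\{t>0\}$ we use $\nabla t=Mn$ and
$$\dv\big((\tr M)\nabla v-M\nabla v\big)=(\tr M)^2-|M|^2=2\alpha tH+\tfrac12t^2H^2-2|\gamma|^2-|M^\circ|^2 .$$
Almost everywhere on the preimage of each rectangle, this gives
\begin{multline*}
\dv X=S_t\alpha+S_u\partial_nu+SH+B_t\Big(\alpha H-\frac{|\gamma|^2}t\Big)\\
+B_u\Big(H\partial_nu-\frac{\gamma\cdot\nabla u}t\Big)+B\Big(\frac{H^2}2-\frac{|M^\circ|^2}{t^2}\Big).
\end{multline*}
Substituting $\alpha=-u-tH$ and completing the square, we obtain (\ref{id}).

Suppose $\cD=0$ on a ball where $t>0$. Then $H$, $\gamma$ and $M^\circ$ vanish, so $n$ is a constant vector $\nu$. Thus $v$ and $u$ depend only on $\nu\cdot x$ there. Moreover $u^2=y(t)$, $\partial_\nu t=-u$ and $\partial_\nu u=q(t)$. The profile solves the same system, and $q$ is smooth. Hence $u=U(\nu\cdot x+c)$ on the ball, and by analyticity everywhere.
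\end{proof}

\section{The one-dimensional profile}\label{prof}

\subsection{Existence and equations}
We denote by $\langle\cdot\rangle$ the average over $x\in(0,\ell)$, and we set $v(x)=\int_0^xt$ and $\kappa=1-2e$.

\begin{lemma}\label{exist}
The infimum (\ref{1D}) is attained and $\kappa>0$. A minimizer satisfies $0<U<1$ on $(0,\ell]$, $U'(\ell)=0$, and
\begin{gather}
U''=2U^3-2U+\lambda v,\qquad U'^2=\kappa+\lambda t^2-2U^2+U^4+2\lambda Uv,\label{EL}\\
\langle U'^2\rangle=\lambda\langle t^2\rangle=\lambda\langle Uv\rangle=\langle U^2-U^4\rangle,\qquad\kappa=\langle U^4\rangle.\label{vir}
\end{gather}
\end{lemma}

\begin{proof}
A small multiple of $\sin(\lambda^{1/4}x)$ shows that $e<\frac12$. By Poincar\'e's inequality, $\ell$ is bounded below along a minimizing sequence. Since $t$ decreases and $\lambda\langle t^2\rangle\leq1$, we have $t(\theta\ell)\leq(\lambda\theta)^{-1/2}$ for $0<\theta<1$. As $W(U)\geq\frac12-U$, the average energy is at least $\frac12(1-\theta)-\ell^{-1}(\lambda\theta)^{-1/2}$. So $\ell$ is also bounded above, and a minimizer exists.

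Suppose $U(x_1)=0$ with $0<x_1<\ell$. The restrictions of $U$ to $(0,x_1)$ and $(x_1,\ell)$ are both admissible, the first with $t-t(x_1)$ in place of $t$. Minimality forces $t(x_1)=0$. But then the energy density on $(x_1,\ell)$ is $\frac12>e$, which is impossible. Hence $U>0$ on $(0,\ell)$, and the first equation in (\ref{EL}) holds.

Dilations give $\langle U'^2\rangle=\lambda\langle t^2\rangle$, and integration by parts gives $\langle t^2\rangle=\langle Uv\rangle$. The quantity $\frac12U'^2-W(U)-\lambda Uv-\frac\lambda2t^2$ is constant and its average is $-e$. This is the second equation in (\ref{EL}). If $U(\ell)=0$, nonnegative variations give $U'(\ell)=0$ and hence $\kappa=0$, which is false. So $U(\ell)>0$ and $U'(\ell)=0$. At a maximum of $U$ we have $2U^3-2U\leq-\lambda v<0$, so $U<1$. Multiplying the equation by $U$ gives the rest of (\ref{vir}).
\end{proof}

The periodic extension of $U$ is analytic. From now on $t\in[0,t_0]$ is the independent variable and a prime denotes $d/dt=-U^{-1}d/dx$. Besides $y$ and $q$ we use
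$$z=1-y,\qquad\omega=\lambda v/U>0,\qquad\psi=-\omega',\qquad r=q/t,\qquad\phi=\psi/t .$$
These functions are smooth on $[0,t_0]$. At $t_0$ this holds because they are even in $x$ and $q(t_0)=(\kappa+\lambda t_0^2)^{1/2}>0$. At $t=0$ the functions $y,\omega,r,\phi$ are even in $t$, and we denote their values there by $y_0,\omega_0,r_0,\phi_0$. Note that $y$ vanishes only at $t_0$. Equations (\ref{EL}) give
\begin{gather}
y'=-2q,\qquad q'=2z-\omega,\qquad y\phi+r\omega=\lambda,\label{sys}\\
q^2=\kappa+\lambda t^2-y(2-y-2\omega).\label{ham}
\end{gather}
Differentiating (\ref{sys}), we find
\begin{gather}
q''=4q+\psi,\qquad(t^2r')'=t^2(4r+\phi),\qquad y(4r+\phi)=(4y-\omega)r+\lambda,\label{req}\\
(y^{3/2}\psi)'=y^{1/2}(\lambda-q'\omega),\qquad y\phi'-3q\phi=-r'\omega,\label{phi1}\\
y\big(\phi''+\tfrac2t\phi'\big)-5q\phi'=k\phi-4\lambda,\qquad k:=5r+4q'+4y-\omega,\quad k'=5r'+8q+5\psi.\label{phi2}
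\end{gather}

\subsection{Monotonicity properties}
The profile need not be monotone on $(0,\ell)$. The next lemma allows for an interval $[0,t_1]$ on which $q\leq0$. Statements about this interval are void when $t_1=0$.

\begin{lemma}\label{shape}
(i) We have $r'\geq0$, $\phi>0$ and $\phi'\leq0$ on $[0,t_0]$.

(ii) There is $t_1\in[0,t_0)$ such that $q\leq0$ on $[0,t_1]$ and $q>0$ on $(t_1,t_0]$. On $[t_1,t_0]$ we have $q'\geq2q$ and $q\leq z$.

(iii) We have $\kappa\geq\frac38y_0^2$ and $r_0\geq1-\frac{21}{16}y_0$.

(iv) If $t_1>0$, then on $[0,t_1]$ we have $y\geq y_0\geq\frac{16}{21}$, $|q|\leq\frac7{18}\psi$ and $\lambda\leq\phi\leq\frac{14}9\lambda$.
\end{lemma}

\begin{proof}
{\bf 1.} Let $(t_1,t_2)$ be a component of $\{q>0\}\cap(0,t_0)$; thus $r'(t_1)\geq0$. We claim that $4r+\phi>0$ on $[t_1,t_2)$. Otherwise let $s_1$ be the first point where this fails. There $r'\geq0$, that is, $r\leq q'$. By (\ref{req}) we have $r>0$, $\phi<0$, $\omega>4y$ and
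$$\lambda\leq(\omega-4y)(2-2y-\omega)\leq(1-3y)^2,\qquad y<\tfrac13\qquad\text{at }s_1 .$$
Let $\omega_\pm=z\pm\sqrt{z^2-\lambda}$ be the roots of $(2z-\omega)\omega=\lambda$. At $s_1$ we have $z^2-\lambda\geq4y(1-2y)\geq y^2$, so $\omega_+\geq1$. Also $q'\omega\geq r\omega>\lambda$, so $\omega>\omega_-$.

Let $s_2\in(s_1,t_0]$ be the next zero of $y\phi=\lambda-r\omega$. On $(s_1,s_2)$ we have $q>0$, so $\omega$, $z$ and $\omega_+$ increase while $\omega_-$ decreases. The function $y^{3/2}\psi$ has a negative minimum in $(s_1,s_2)$. At that point $q'\omega=\lambda$ by (\ref{phi1}), so $\omega=\omega_+\geq1$. Hence $\omega(s_2)\geq1$ and $0<r(s_2)\leq\lambda$. This gives $q^2\leq\lambda t^2$ at $s_2$, contradicting (\ref{ham}).

The claim shows that $r$ increases on $(t_1,t_2)$. So $t_2=t_0$ and the component is unique. Integrating $(y^{3/2}\phi)'=-y^{1/2}r'\omega$ back from $t_0$ gives $\phi>0$ on $[t_1,t_0)$, and $\phi(t_0)>0$ by (\ref{phi1}). On $[0,t_1]$, (\ref{sys}) gives $\phi\geq\lambda$. Next,
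\begin{equation}\label{q2q}
(q'-2q)'=\psi-2(q'-2q).
\end{equation}
Thus $2q\leq q'\leq2z$ on $[t_1,t_0]$, which proves (ii).

{\bf 2.} Let $t_1>0$. Then $\omega_0\geq2-2y_0$, while $y_0+2\omega_0<2$ by (\ref{ham}). Hence $y_0>\frac23>\omega_0$, and $4y-\omega$ is positive and increasing on $[0,t_1]$. Suppose $r'<0$ on a maximal subinterval of $(0,t_1)$. Then $t^2r'$ vanishes at both ends, so its derivative is negative at some point and positive at a later one. This is impossible by (\ref{req}), since $(4y-\omega)r+\lambda$ decreases there. So $r'\geq0$ everywhere.

{\bf 3.} Integrating the $x$-derivatives of $tU$ and $tU^3$ gives $\langle y\rangle=\langle tq\rangle$ and $\langle y^2\rangle=3\langle tqy\rangle$. Since $r$ increases, $tq\geq2\int_0^tq=y_0-y$. Therefore $\langle y\rangle\geq\frac12y_0$ and $\kappa=\langle y^2\rangle\geq\frac34y_0\langle y\rangle\geq\frac38y_0^2$. By (\ref{ham}), $\omega_0\leq1-\frac{11}{16}y_0$, and (iii) follows.

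If $t_1>0$, then $r_0\leq0$, so $y_0\geq\frac{16}{21}$ and $4y_0-\omega_0\geq\frac{18}7$. As $4r_0+\phi_0\geq0$, (\ref{req}) and (\ref{sys}) give on $[0,t_1]$
$$|r|\leq|r_0|\leq\frac\lambda{4y_0-\omega_0}\leq\frac7{18}\phi,\qquad\phi_0\leq\frac{4\lambda}{4y_0-\omega_0}\leq\frac{14}9\lambda .$$

{\bf 4.} We now know that $k'\geq0$. Suppose $\phi'>0$ on a maximal interval. Then $t^2y^{5/2}\phi'$ vanishes at both ends. By (\ref{phi2}) its derivative has the sign of $k-4\lambda/\phi$, which increases on the interval. This is impossible. So $\phi'\leq0$, which completes (i) and (iv).
\end{proof}

\section{A cubic subsolution}\label{sub}

\subsection{Definitions and identities}
Let $Q=3U^{-3}\int_0^xU^2(z-\omega)\,dx$. This is even in $x$ and vanishes at $x=\ell$ by (\ref{vir}). So it is a smooth odd function of $t$, up to $t_0$. With $b=Q'$ it satisfies
\begin{equation}\label{Q1}
yb=3(qQ+\omega-z).
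\end{equation}
We introduce
\begin{gather*}
P=q+yQ,\qquad d=Q-P=zQ-q,\qquad V=Q/t,\qquad m=q'-2qQ,\\
h=\tfrac12(1-Q^2),\qquad g=h-\tfrac13b,\qquad\xi=q+\tfrac23yQ-t\omega .
\end{gather*}
From (\ref{sys}), (\ref{ham}) and (\ref{Q1}) one computes
\begin{gather}
m=\omega-\tfrac23yb=z-qQ-\tfrac13yb,\qquad P'=m+yb,\qquad\hP=\xi+\tfrac13y\hQ,\label{alg}\\
\xi'=t\psi+\tfrac23qQ,\qquad y\xi'-q\xi=\lambda t^2-q^2,\label{xi}\\
P'+PQ-1=-2gy,\qquad\kappa+\lambda t^2-P^2=2gy^2.\label{HJ}
\end{gather}
By (\ref{HJ}), the function $S=Pu-\frac13Qu^3$ has $G=g(u^2-y)^2$. So it is a subsolution once we know that $g\geq0$.

Differentiating (\ref{Q1}) once and twice, we get
\begin{gather}
yb'=5qb+3q'Q-3\psi-6q=(5q-2yQ)b-12qh+3(Q\omega-\psi),\label{Q2}\\
-yb''+7qb'+(8q'+4y)b=6\omega-3Q\psi+3\psi'.\label{Q3}
\end{gather}
Set $T=t^2r'\geq0$ and $w=-\phi'/\phi\geq0$, and let
$$\cL\eta=-y\eta''+\big(7q+\tfrac{2y}t\big)\eta'+(8q'-5r+4y)\eta .$$
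Then (\ref{Q2}), (\ref{Q3}) and the second identity in (\ref{xi}) give
\begin{align}
\cL\hQ&=6\xi+5VT+3t\psi(Q+w),\label{LQ}\\
\cL\xi&=4q\xi'+(7q'-3r+4y)\xi+2rT.\label{Lxi}
\end{align}
By Lemma \ref{shape}, $8q'-5r+4y\geq3r+4y>0$. Hence $\cL$ obeys the maximum principle. No boundary condition is needed at $t_0$, because $y=0$ and $q>0$ there.

\subsection{Estimates on the coefficients}

\begin{lemma}\label{coef}
The following hold on $(0,t_0]$.
\begin{itemize}
\item[(i)] $Q>0$, $\xi>0$ and $\psi\leq\frac23Q\omega$. In particular $t\omega\leq q+\frac23yQ$.
\item[(ii)] $\hQ\geq0$. Thus $V$ is nonincreasing, and $b\leq V\leq\frac{15}{16}$.
\item[(iii)] $Q<1$.
\item[(iv)] $w\leq\min(\frac43t,2)$.
\item[(v)] $0<b\leq\frac{12}5h$. In particular $g>0$.
\item[(vi)] On $[t_1,t_0]$ we have $2q(1-Q)\leq m\leq\omega$ and $-q(1-Q)^2\leq d\leq\frac14Q$.
\item[(vii)] $t\xi'\geq2\xi$ and $\xi\leq\frac12t$.
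\end{itemize}
\end{lemma}

\begin{proof}
(i) The functions $y^{3/2}Q$ and $y^{1/2}\xi$ vanish at $0$ and $t_0$. Their derivatives have the signs of $\omega-z$ and $\lambda-r^2$. Each of these changes sign once, from positive to negative, since $(\omega-z)'=-\psi-2q<0$ and $r>-\sqrt\lambda$ increases. So $Q,\xi>0$; at $t_0$ use (\ref{Q1}) and (\ref{xi}). For $Z=(2Q\omega-3\psi)/t$, equations (\ref{sys}), (\ref{phi1}) and (\ref{Q1}) give
$$yZ'-3qZ=-3\omega\xi/t^2-2yQ\phi\leq0 .$$
So $y^{3/2}Z$ decreases to zero, and $Z\geq0$.

(ii) By (\ref{LQ}) and the maximum principle, $\hQ\geq0$. By (\ref{HJ}), $g(0)=\kappa/(2y_0^2)\geq\frac3{16}$, so $V(0)=b(0)\leq\frac{15}{16}$.

(iii) We have $\omega\geq\omega(t_0)=\lambda t_0/q(t_0)\geq\lambda t$. On $[0,t_1]$, (\ref{q2q}) and Lemma \ref{shape}(iv) give $q'-2q\leq\frac79\lambda t<\omega$. Since
$$\tfrac23yb=\omega-(q'-2q)-2q(1-Q),$$
we get $b>0$ at $t_1$ and at all points of $[0,t_1]$ where $Q\leq1$. So the maximum of $Q$ on $[t_1,t_0]$ is not attained at $t_1$. At a maximum point $b\geq0$, $yb=0$ and $yb'\leq0$, and then (\ref{Q2}) and (i) force $h>0$. Thus $Q<1$ on $[t_1,t_0]$. At the last point of $[0,t_1]$ with $Q=1$, if there were one, we would have $b\leq0$, which was excluded. This proves (iii), and also $b>0$ on $[0,t_1]$.

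(iv) By (\ref{phi1}),
\begin{equation}\label{yw}
yw=r'\omega/\phi-3q .
\end{equation}
On $[0,t_1]$ we have $r'\leq\frac13\phi_0t\leq\frac{14}{27}\phi t$, $|q|\leq\frac7{27}Q\omega$ and $t\omega\leq\frac23yQ$. So $w\leq\frac{70}{81}Q$ there, which suffices.

On $[t_1,t_0]$ let $\bar w=\min(\frac43t,2)$. By (\ref{phi2}), the derivative of
$$t^2y^{5/2}(w-\bar w)\exp\Big(-\int_0^t(w+\bar w)\Big)$$
is a positive multiple of
$$\cG=4\lambda/\phi-k+5q\bar w-y\big(\bar w'+\tfrac2t\bar w-\bar w^2\big).$$
If (iv) fails, this function has a positive interior maximum. It is not at $t=\frac32$, where $\cG$ jumps upward. At the maximum, $w>\bar w$, $\cG=0$ and $\cG'\leq0$.

If $t<\frac32$, then
$$\cG'=4\lambda w/\phi-5r'-5\psi+\tfrac{20}3(q+tq')-\tfrac{32}9t^2q+\tfrac{32}9ty .$$
By (i) and (ii), $\omega/\phi\geq\frac32$. So (\ref{sys}) and (\ref{yw}) give $4\lambda w/\phi\geq4yw+8q$ and $5r'\leq\frac{10}3yw+10q$. Further, $5\psi\leq\frac{10}3t\omega\leq\frac{10}3q+\frac{20}9ty$ and $\frac{32}9t^2q\leq\frac83tq'$. Hence $\cG'>0$, a contradiction.

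If $t>\frac32$, we use $\cG=0$ to eliminate $4\lambda/\phi$ and obtain
$$\cG'>18(q'-2q)+18r+8y/t-2\omega-5\psi-5r'.$$
Here $5r'\leq\frac5t(q'-2q)+10r$ and $2\omega+5\psi\leq\frac{16}3\omega\leq\frac{16}3(r+y/t)$. Again $\cG'>0$.

(v) By (iv), $\psi'>-2\psi$. So the right side of (\ref{Q3}) exceeds $6\omega-9\psi\geq0$, and the minimum principle on $[t_1,t_0]$ gives $b>0$. For $j=12h-5b$, (\ref{Q2}) gives
$$yj'-5qj=-2yQb-15(Q\omega-\psi)\leq0 .$$
So $y^{5/2}j$ decreases to zero, and $j\geq0$.

(vi) The bounds on $m$ follow from $q'\geq2q$ and (\ref{alg}). The lower bound on $d$ follows from the identity $d=Qm+\frac13yQb-2hq$. The ratio $\delta=d/Q$ satisfies
$$Q\delta'+(1+\tfrac13b)\delta=\tfrac13b-2gq/Q\leq\tfrac13b,\qquad b<1 .$$
If $t_1=0$, this equation gives $\delta(0)<\frac14$. If $t_1>0$, then $\delta(t_1)=z(t_1)<\frac14$. In both cases $\delta$ stays below $\frac14$.

(vii) We have $(t\xi'-2\xi)'=t\psi-J+\frac23tqb$, where $J=t^2w\psi-\frac23TQ$. By (\ref{yw}) and (i),
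\begin{equation}\label{J}
yJ\leq q(T-3t^2\psi).
\end{equation}
On $[0,t_1]$ we have $t|q|\leq\frac7{27}t\omega\leq\frac{14}{81}y$. So $J\leq\frac{14}{27}t\psi$ there, while $\frac23t|q|b\leq\frac7{27}t\psi$. On $(t_1,t_0)$, suppose that $J>t\psi$. Since $w\leq2$, we get $\frac23TQ<(2t-1)t\psi$. Then (\ref{J}) yields $\frac23yQ<q(2t-1-2tQ)$. This contradicts $2tq(1-Q)\leq t\omega\leq q+\frac23yQ$. Hence $t\xi'-2\xi$ is nondecreasing, and so nonnegative. Finally,
$$2\xi/t\leq\xi'\leq\tfrac23Q(t\omega+q)=\tfrac23Q\big(2q+\tfrac23yQ-\xi\big)\leq\tfrac23Q(2-\xi).$$
Thus $\xi\leq2tQ/(3+tQ)\leq2tQ/(3+Q^2)\leq t/2$.
\end{proof}

\section{Key inequalities}\label{key}

We now bound $\hQ$ in terms of $\xi$. Put
$$\sigma=\frac{3th}Q,\qquad\beta=\frac{tb}Q,\qquad\tau=tQ .$$
Then $\hQ=Q(1-\beta)$ and $3tg=Q(\sigma-\beta)$. Lemma \ref{coef} gives
\begin{equation}\label{sbt}
0<\beta\leq\min(1,\tfrac45\sigma),\qquad\tau+\tfrac23\sigma=\frac1V\geq\frac{16}{15},\qquad t\sigma'=\sigma(1-\beta)-3\beta\tau .
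\end{equation}
Since $\sigma\geq\frac85(1-Q^2)$, we also have
\begin{equation}\label{late}
\sigma\leq1\quad\Longrightarrow\quad\tau\geq\tfrac25,\quad Q\geq\tfrac35 .
\end{equation}
Let $K=tm-q=T-2\tau q$. Using (\ref{alg}) and (\ref{req}), we find
\begin{equation}\label{K}
\tfrac23y\hQ=\xi+K,\qquad K'+2QK=t\psi+qQ\big(\tfrac83\sigma-2\beta-4\big).
\end{equation}
We also write $\Psi=\int_0^ts\psi\,ds$ and $I=\int_0^{\min(t,t_1)}s|q|\,ds$. By (\ref{req}) and (\ref{xi}),
\begin{equation}\label{TPsi}
T=\Psi+4\int_0^tsq\,ds,\qquad\xi=\Psi+\frac23\int_0^tqQ\,ds .
\end{equation}
Since $T\geq0$, it follows that $4I\leq\Psi$.

\begin{lemma}\label{forward}
On $[0,t_1]$ we have $K\leq\frac53\xi$ and $y\hQ\leq4\xi$. On $[t_1,t_0]$ we have $K\leq\xi+q\varphi$, where $\varphi=\min(\frac23\sigma-1,\sigma-\frac43)$. Equivalently,
\begin{equation}\label{E1}
3\xi\geq y\hQ+q\max\big(\tfrac32-\sigma,\ 2-\tfrac32\sigma\big).
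\end{equation}
\end{lemma}

\begin{proof}
On $[0,t_1]$ the function $|r|$ decreases, so $t^2|q|\leq3I$. Since $V\leq\frac{15}{16}$, we get $K\leq\Psi+\frac{13}8I$ and $\xi\geq\Psi-\frac58I$. With $4I\leq\Psi$ this gives $K\leq\frac53\xi$. At $t_1$ we have $K=\Psi-4I\leq\xi$.

Let $\Theta=\xi+q\varphi-K$ on $[t_1,t_0]$, so that $\Theta(t_1)\geq0$. It suffices to show that $\Theta'\geq0$ a.e.\ on $\{\Theta<0\}$. Put $a=d\varphi/d\sigma$. From (\ref{sbt}), (\ref{K}) and $tq'=K+q+2\tau q$,
$$t\Theta'=(2\tau+\varphi)K+q\Big[\varphi+a\sigma(1-\beta)+\tau\big(\tfrac{14}3+2\varphi-\tfrac83\sigma+(2-3a)\beta\big)\Big].$$
By (\ref{sbt}), $2\tau+\varphi\geq0$. If $\sigma\geq1$, then $a=\frac23$. Using $K\geq q\varphi$ and (\ref{sbt}), we get
$$t\Theta'\geq\tfrac23q\big[\sigma(\tfrac23\sigma-\beta)+\tau\big]\geq\tfrac23q\big[\tfrac23\sigma^2-\tfrac53\sigma+\tfrac{16}{15}\big]\geq0,$$
since the last quadratic has negative discriminant. If $\sigma\leq1$, then $a=1$. Adding $K\geq\xi+q\varphi$ and $K\geq-\xi$ gives $K\geq q\varphi/2$. With $\beta\leq\frac45\sigma$ we obtain
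$$t\Theta'\geq q\Big[-\tfrac49+\tfrac23\sigma-\tfrac3{10}\sigma^2+\tau\big(\tfrac23-\tfrac7{15}\sigma\big)\Big]\geq\frac q{450}\big(120-124\sigma+5\sigma^2\big)\geq0 .\qedhere$$
\end{proof}

Inequality (\ref{E1}) says little about $\hQ$ where $y$ is small. The next lemma covers that region.

\begin{lemma}\label{backward}
On $[t_1,t_0]$ we have $\hQ\leq12\xi$ and $(y_0-y)Q\leq\frac92\xi$. If $y_0\leq\frac58$, then $\hQ\leq8\xi$.
\end{lemma}

\begin{proof}
Write $\xi=\xi_1+\xi_2$ with $\xi_2=\frac23\int_{t_1}^tqQ$. Then $\xi_1\geq\Psi-\frac58I\geq\frac{27}{32}\Psi$. Since $V$ decreases and $r$ increases,
$$\xi_2\geq\frac23V\int_{t_1}^tsq\,ds\geq\frac49Q\int_{t_1}^tq\,ds\geq\frac29Q(y_0-y).$$
This proves the second assertion. With (\ref{TPsi}) it also gives $VT\leq\xi_1+6\xi_2$. Since $\phi$ decreases, $t^2\psi\leq3\Psi$. By Lemma \ref{coef}(iv), $3t\psi(Q+w)\leq7t^2\psi\leq25\xi_1$. Therefore (\ref{LQ}), (\ref{Lxi}) and Lemma \ref{coef}(vii) yield
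$$\cL\hQ\leq36\xi,\qquad\cL\xi\geq\big(8r+4(q'+y)\big)\xi .$$
The function $q'+y=2-y-\omega$ increases on $[t_1,t_0]$. At $t_1$ it is at least $\frac34$. Indeed, it is at least $y_0\geq\frac{16}{21}$ if $t_1>0$, and at least $\max(y_0,1-\frac5{16}y_0)$ if $t_1=0$. So $\cL(12\xi-\hQ)\geq0$. By Lemma \ref{forward}, $12\xi\geq\hQ$ at $t_1$, and the maximum principle applies.

If $y_0\leq\frac58$, then $t_1=0$ and $8r+4(q'+y)\geq12r_0+4y_0\geq12-\frac{47}4y_0>\frac92$. So we may replace $12$ by $8$.
\end{proof}

Define
\begin{equation}\label{fmu}
f=\tfrac13Q(1-\sigma)_+,\qquad\mu=\tfrac13\hQ-f .
\end{equation}
Thus $\mu=\frac13\hQ$ if $\sigma\geq1$, and $\mu=tg$ if $\sigma\leq1$.

\begin{lemma}[Main Lemma]\label{mainlemma}
On $(0,t_0]$ we have $f\leq\frac74\xi$ and
\begin{equation}\label{M}
zf+\frac{\mu^2}{4tg}\leq\min\Big(\frac23,\frac1\sigma\Big)\xi .
\end{equation}
\end{lemma}

\begin{proof}
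{\bf 1.} Let $\sigma\leq1$. The left side of (\ref{M}) is $zf+\mu/4$. On $[0,t_1]$ we have $z\leq\frac14$ and $f+\mu=\frac13\hQ\leq\frac74\xi$, which proves both claims. On $[t_1,t_0]$, (\ref{E1}) reads
\begin{equation}\label{E1b}
\xi\geq y(f+\mu)+\frac qQ\Big(2f+\frac{th}2\Big).
\end{equation}
Here $th\geq\mu$, and $q/Q\geq(\frac34-y)_+$ by Lemma \ref{coef}(vi). So $\xi\geq\max(\frac32z,\frac34)f+\frac38\mu$, and both claims follow.

{\bf 2.} Let $\sigma\geq1$. Then $f=0$ and
$$\frac{\mu^2}{4tg}=\frac{\hQ}{12}\,\frac{1-\beta}{\sigma-\beta}\leq\frac{\hQ}{12\sigma}.$$
As $\hQ\leq12\xi$, it remains to prove that $\hQ\leq8\sigma\xi$. By the preceding lemmas we may assume $t\geq t_1$, $\sigma\leq\frac32$ and $y_0\geq\frac58$. If $y\geq\frac34(1-\frac1\sigma)$, then (\ref{E1}) and $Q\geq\hQ$ give
$$3\xi\geq\hQ\Big[y+\big(\tfrac34-y\big)\big(\tfrac32-\sigma\big)\Big]\geq\frac{3\hQ}{8\sigma}.$$
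Otherwise $y_0-y\geq\frac3{4\sigma}-\frac18\geq\frac9{16\sigma}$, and Lemma \ref{backward} gives $\hQ\leq Q\leq8\sigma\xi$.
\end{proof}

\section{Proof of Proposition \ref{calib}}\label{constr}

\subsection{Reduction to two inequalities}
For $|u|\leq1$ we take
$$S=P(t)u-\tfrac13Q(t)u^3,\qquad B=B_0(t)-u^2D(t),$$
where $B_0$, $D$ and the extensions of $P,Q$ beyond $t_0$ are chosen below. For $\pm u\geq1$ we set $S(t,u)=S(t,\pm1)$ and $B(t,u)=B_1(t):=B_0-D$. For $|u|\leq1$ and $Y=u^2$,
$$G=g_0+g_1Y+gY^2,\qquad F=u(\mu_0+\mu Y),$$
where, for all $t>0$,
\begin{gather*}
g_0=\tfrac12(\kappa+\lambda t^2-P^2),\qquad g_1=P'+PQ-1,\qquad g=\tfrac12(1-Q^2)-\tfrac13Q',\\
\mu_0=B_0'-\hP+2PD,\qquad\mu=\tfrac13\hQ-D'-2QD .
\end{gather*}
We shall arrange the following. For $t\leq t_0$, $G=g(Y-y)^2$ and $F=u\mu(Y-y)$. For $t>t_0$, $g_0>0$, $g_1\geq0$ and $g>0$, with $\mu_0=0$ wherever $g_1=0$. Put $\pi=\mu_0^2/(4g_1)$ where $t>t_0$ and $g_1>0$, and $\pi=0$ elsewhere. We shall prove that, for $t>0$,
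\begin{align}
\cA_0&:=tB_0'-\tfrac12B_0-\pi>0,\label{A0}\\
\cA_1&:=tB_1'-\tfrac12B_1-2D^2-\frac{\mu^2}{4g}-\tfrac18B_1'^2-\pi>0,\label{A1}
\end{align}
together with
\begin{equation}\label{side}
D\geq0,\qquad B_1>0,\qquad P'-\tfrac13Q'\geq0 .
\end{equation}

These properties imply (C2). Indeed, $A$ is affine in $Y$, so $A>Y\mu^2/(4g)+\pi$ for $0\leq Y\leq1$. Completing squares gives (C2) for $|u|\leq1$; note that $S_u=P-Qy=q$ when $u^2=y$. For $u\geq1$, the form $G+FH+AH^2$ equals its value at $u=1^-$ plus
$$\tfrac12(S_u+B_uH)^2\big|_{u=1^-}+W(u)+(u-1)\big(P'-\tfrac13Q'+B_1'H\big).$$
Since $W(u)\geq2(u-1)^2$, this is at least $-\frac18B_1'^2H^2$. So the form is positive, by (\ref{A1}) and $G(t,1^-)>0$. The case $u\leq-1$ is symmetric.

\subsection{The range $t\leq t_0$}\label{inner}
With $f$ as in (\ref{fmu}), let
$$D'+2QD=f,\qquad D(0)=0,\qquad B_0=\Xi+yD,\qquad\Xi=\int_0^t\xi .$$
Then
\begin{equation}\label{Bprime}
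B_0'=\xi+yf-2PD,\qquad B_1=\Xi-zD,\qquad B_1'=\xi-zf+2dD .
\end{equation}
So $\mu$ agrees with (\ref{fmu}), and $\mu_0=-y\mu$ by (\ref{alg}). Together with (\ref{HJ}), this gives the required form of $G$ and $F$. From $G(t,1^-)\geq0$ we get
$$P'-\tfrac13Q'\geq e-\tfrac\lambda2t_0^2=\tfrac12(1-q(t_0)^2)\geq0 .$$

{\bf 1.} {\it Bounds on $D$.} By Lemma \ref{coef}(vii) and the bound $f\leq\min(\frac13Q,\frac74\xi)$,
\begin{equation}\label{Db}
\Xi\leq\tfrac13t\xi,\qquad0\leq D\leq\min\big(\tfrac16,\tfrac7{12}t\xi\big),\qquad2D^2\leq\tfrac1{10}t\xi .
\end{equation}
To see the last bound, note that wherever $20D^2\geq t\xi$ we have
$$t^2f^2\leq\tfrac7{12}\tau\,t\xi\leq12\tau D^2\leq(2\tau+\tfrac32)^2D^2 .$$
Hence $tD'\leq\frac32D$, and $D^2/(t\xi)$ is nonincreasing there.

Since $Q$ and $\tau$ increase, (\ref{late}) shows that $\tau\geq\frac25$ and $Q\geq\frac35$ wherever $D>0$. In particular $D=0$ for small $t$. There $B=\Xi$ is smooth and even, which gives the regularity at $t=0$ required in (C1). Also, (\ref{A1}) gives $G+FH+AH^2\geq(1-u^2)G$ for such $t$, and $G(0,0)=\kappa/2$. This is (C3).

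{\bf 2.} {\it Proof of (\ref{A1}).} Let $d_-=\max(-d,0)$, which vanishes where $q\leq0$. We use Lemma \ref{coef}(vi), the bound $q\leq z$, and $2t(1-Q)\leq\frac23\sigma$. Where $D>0$ they give
\begin{equation}\label{dm}
2td_-\leq\tfrac4{15}\sigma z,\qquad2td_-\leq(1-Q)t\omega\leq(1-Q)(z+\tfrac23yQ)\leq\min\big(\tfrac25,\ \tfrac z2+\tfrac16\big).
\end{equation}
Let $p=\xi-zf-2d_-D$. By (\ref{M}), (\ref{Db}) and (\ref{dm}), $0<p\leq\xi$. Also $p\leq B_1'\leq t$, because $P\geq tP'>0$ gives $d\leq Q$. In particular $B_1>0$, and
$$tB_1'-\tfrac18B_1'^2\geq tp-\tfrac18p^2\geq tp-\tfrac1{16}t\xi .$$
Since $1-\frac1{16}-\frac16-\frac1{10}=\frac23+\frac1{240}$, we obtain
\begin{equation}\label{A1est}
\cA_1\geq\Big(\frac23+\frac1{240}\Big)t\xi-t\Big(zf+\frac{\mu^2}{4tg}\Big)+D\Big(\frac z2-2td_-\Big).
\end{equation}
If $\sigma\leq\frac{15}8$, the last term is nonnegative and (\ref{M}) gives $\cA_1>0$. If $\sigma>\frac{15}8$, the last term is at least $-\frac7{72}t\xi$ and the middle one is at least $-\frac8{15}t\xi$. Again $\cA_1>0$.

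{\bf 3.} {\it Proof of (\ref{A0}).} The inequality holds for small $t$. Suppose $\cA_0$ has a first zero $t\leq t_0$. There
\begin{equation}\label{zero}
0<B_0'=\frac{B_0}{2t}\leq\frac\xi6+\frac y{12t}.
\end{equation}
We show that the left derivative $\cA_0'=tB_0''+\frac12B_0'$ is positive, which is a contradiction.

If $f=f'=0$ at $t$, then $tP'\leq P$ and (\ref{Bprime}) give $tB_0''\geq2\xi-2PD\geq\xi>0$.

Otherwise $\sigma\leq1$ and $f'=\frac13b-h+\tau b$. Differentiate (\ref{Bprime}), and use $P'=m+yb$, $D\leq\frac16$ and the identity $-2PD'=2Q(\xi-B_0')-2qf$. We get
\begin{multline*}
\cA_0'\geq t\big(t\psi+\tfrac23\sigma qQ\big)+yQ\big(\tau\beta-\tfrac13\sigma\big)-2(K+q)D\\
+2\tau\xi-\tfrac23\tau(1-\sigma)q-\big(2\tau-\tfrac12\big)B_0' .
\end{multline*}
By (\ref{zero}) and $1-\frac1{4\tau}\leq\tau$, we have $(2\tau-\frac12)B_0'\leq(\frac\tau3-\frac1{12})\xi+\frac16\tau yQ$.

Let $t\geq t_1$. The first term is at least $\sigma t\xi'\geq2\sigma\xi$, and $K+q\leq\xi+\frac23\sigma q$. The coefficient of $\xi$ is then $2\sigma-\frac14+\frac53\tau\geq\sigma+\frac43\tau$. Hence
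$$\cA_0'\geq\big(\sigma+\tfrac43\tau\big)\xi+yQ\big(\tau\beta-\tfrac13\sigma-\tfrac16\tau\big)-q\big(\tfrac29\sigma+\tfrac23\tau(1-\sigma)\big).$$
Inserting (\ref{E1}) and using $\tau\geq\frac25$, we find
\begin{align*}
\cA_0'&\geq yQ\Big(\frac5{18}\tau(1+2\beta)-\frac{\sigma\beta}3\Big)+q\Big(\frac29\tau+\frac49\sigma-\frac12\sigma^2\Big)\\
&\geq\frac{yQ(1-\beta)}9+\frac q{30}>0 .
\end{align*}

Let $t<t_1$. The first term is at least $t\xi'\geq2\xi$. By Lemma \ref{forward}, $K+q\leq\frac53\xi$ and $4\xi\geq yQ(1-\beta)$. So
\begin{align*}
\cA_0'&\geq\big(\tfrac43+\tfrac53\tau\big)\xi+yQ\big(\tau\beta-\tfrac13-\tfrac16\tau\big)\\
&\geq yQ\Big(\frac\tau4+\frac7{12}\tau\beta-\frac\beta3\Big)\geq\frac{yQ(1-\beta)}{10}>0 .
\end{align*}
This proves (\ref{A0}) on $(0,t_0]$.

\subsection{The range $t>t_0$}
At $t_0$ we have $y=0$, $P=q\leq1$, $P'=1-PQ=\omega$ and $\hP=\xi$. Moreover $P$ is tangent there to the strictly convex function $(\kappa+\lambda t^2)^{1/2}$. Our extension of $P$ will be $C^1$, concave and increasing, so $g_0>0$ for $t>t_0$.

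\medskip
{\it Case 1: at $t_0$, either $\sigma\leq1$ or $Q\leq8\xi$.} In this case $Q,h,f,\xi,\sigma,\tau,\omega$ denote the values at $t_0$. Let $\rho=P(t_0)/Q\geq\frac34$, $D_0=D(t_0)$ and $s=t-t_0$. We keep $Q$ constant and set
$$P=\rho Q+\omega s,\qquad D'+2QD=f,\qquad B_0'=\xi-2\rho QD .$$
Then
$$g=h,\qquad g_1=\omega Qs,\qquad\mu=\tfrac13Q-f,\qquad\mu_0=2\omega sD,\qquad\pi=\omega sD^2/Q .$$
If $\sigma\leq1$, then $\mu=t_0h$, and (\ref{E1b}) gives
\begin{equation}\label{end}
\xi\geq\rho(2f+\tfrac12\mu).
\end{equation}
If $\sigma\geq1$, then $\mu^2/(4t_0h)=Q/(12\sigma)$. In both cases (\ref{M}) holds at $t_0$ with the new $\mu$ and $g$. So $\cA_0,\cA_1>0$ at $t_0^+$, by Section \ref{inner}.

If $f=D_0=0$, then $\cA_0$ and $\cA_1$ increase and we are done. Otherwise $\tau\geq\frac25$, $Q\geq\frac35$ and $\rho\leq2$. For $i=0,1$,
$$B_i'=p+c_i\exp(-2Qs),\qquad p=\xi-\rho f\geq\tfrac12\xi,\qquad c_i=(\rho-i)D'(t_0).$$
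So $B_1'$ lies between $B_1'(t_0)$ and $p$, and (\ref{side}) holds. Next, $(2D^2)'\leq f^2/(2Q)\leq\xi/9$. Since $D\leq\max(D_0,f/(2Q))$ and $t_0\omega\leq\rho Q$, we also have
$$\frac\pi s\leq\frac{\rho D^2}{t_0}\leq\max\Big(\frac1{10},\frac1{24\tau}\Big)\xi\leq\frac\xi9 .$$
Hence $2D^2-2D_0^2+\pi\leq\frac12ps$, and therefore
$$\cA_i\geq a_i:=tB_i'-\tfrac12B_i-\tfrac12ps-i\Big(\tfrac18B_1'^2+2D_0^2+\frac{\mu^2}{4h}\Big),\qquad a_i(t_0)>0 .$$
If $c_i\leq0$, then $a_i'=B_i''\big(t-\frac1{4Q}-\frac i4B_1'\big)\geq0$, so $a_i>0$.

If $c_i>0$, then $B_i'\geq p$ and $B_i\leq\frac13t_0\xi-iD_0+ps+c_i/(2Q)$. So
$$a_i\geq t_0p-\tfrac16t_0\xi-\frac{c_i}{4Q}-i\Big(\tfrac1{16}t_0\xi+\tfrac1{10}t_0\xi+\frac{\mu^2}{4h}-\tfrac12D_0\Big).$$
There are three possibilities.
\begin{itemize}
\item $i=0$. Then $c_0\leq\rho f\leq\frac12\xi$, so $a_0\geq(\frac12-\frac16-\frac5{16})t_0\xi>0$.
\item $i=1$, $\rho<1$ and $D'(t_0)<0$. Then $c_1\leq\frac12QD_0$ and $p\geq\xi-f$. So $a_1\geq\frac1{240}t_0\xi$ by (\ref{M}).
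\item $i=1$, $\rho>1$ and $D'(t_0)>0$. Then $\sigma<1$, and (\ref{end}) gives $p-\frac14\mu\geq\frac12\xi$. By Lemma \ref{coef}(vi), $c_1\leq(1-Q)^2\rho f\leq\frac2{25}\xi$. So $a_1\geq(\frac12-\frac16-\frac1{20}-\frac1{16}-\frac1{10})t_0\xi>0$.
\end{itemize}

\medskip
{\it Case 2: at $t_0$, $\sigma>1$ and $Q>8\xi$.} Lemma \ref{backward} gives $y_0<\frac9{16}$, so $t_1=0$.

We claim that $D=0$ on $[0,t_0]$. Otherwise there is a point with $\sigma=1$ and $\sigma'\geq0$. There $\beta\leq\frac12$ by (\ref{sbt}) and (\ref{late}), and (\ref{E1}) gives $3\xi\geq\frac12P\geq\frac38Q$. Since $\xi/Q$ increases, this contradicts $Q>8\xi$ at $t_0$.

We keep $D=0$ and $B_0'=\xi:=\hP$ for all $t>t_0$, so $\mu_0=0$. With the constant $V=V(t_0)$, we first extend by
$$Q=Vt,\qquad P'=1-PQ .$$
Then $g_1=\mu=0$, and $g>0$ as long as $\sigma=3h/V>1$. Let $\Theta=P(1+V+Q^2)-2Q$. The inequality $\Theta\geq0$ is equivalent to $3\xi\geq P(\frac32-\sigma)$, so it holds at $t_0$ by (\ref{E1}). It persists while $\sigma\geq1$, because at a zero of $\Theta$,
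$$\Theta'=\frac{1-(V-Q^2)^2}{1+V+Q^2}>0 .$$
For $\sigma\geq1$ we have $V+Q^2\leq1+\frac13V\leq\frac{21}{16}$, so $P\geq\frac{32}{37}Q$. At $\sigma=1$ this gives $\xi\geq\frac16P>\frac17Q$. Hence there is a first $t_2>t_0$ with $\xi=\frac17Q$, and $\sigma>1$ on $[t_0,t_2]$.

On this interval $tP'=P-\xi>\frac13Q$. So (\ref{side}) holds, $P$ is concave, and $\xi'=Q(2P-\xi)$ lies between $QP$ and $2QP$. At $t_0$, (\ref{K}) gives $\xi+T=2tQP$, and $T\geq\xi$ by (\ref{TPsi}). So $\xi\leq tQP$ at $t_0$. This persists, because $(tQP)'\geq2QP$. Therefore $t\xi'\geq\xi$, $B_0\leq\frac12t\xi$, and
$$tB_0'-\tfrac12B_0-\tfrac18B_0'^2>\tfrac7{12}t\xi\qquad\text{on }[t_0,t_2].$$
For $t>t_2$ we take $Q$ constant and $P$ affine. Then $g_1\geq0$, $\xi$ is constant, and the left side above increases. On the other hand
$$\frac{\mu^2}{4g}=\frac{t_2Q}{12\sigma(t_2)}\leq\frac7{12}t_2\xi .$$
So (\ref{A0}) and (\ref{A1}) hold for all $t>t_0$.

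In both cases $S$ and $B$ grow at most linearly in $t$, and (C1) holds. This proves Proposition \ref{calib}.\qed

\section{Proof of Theorem \ref{main}}\label{pf1}

If $\lambda\geq1$, then $\int u^2=\int\nabla u\cdot\nabla v\leq\frac12\int(|\nabla u|^2+\lambda|\nabla v|^2)$. Hence $E(u)\geq\frac12|\Omega|+\frac12\int u^4$, which is the assertion.

Let $\lambda<1$. By density it suffices to prove (\ref{bound}) for $u$ smooth up to the boundary. Integrating (\ref{id}), we obtain
$$E(u)-e|\Omega|=\int_\Omega\cD\,dx+\int_{\partial\Omega}X\cdot n_\Omega\,d\mathcal H^{N-1},$$
where $n_\Omega$ is the outer normal. On a torus the last term is absent. On a domain, differentiating $\nabla v\cdot n_\Omega=0$ along $\nabla v$ gives
$$X\cdot n_\Omega=Bt^{-2}\,\mathrm{II}(\nabla v,\nabla v),$$
where $\mathrm{II}$ is the second fundamental form of $\partial\Omega$. This is nonnegative when $\Omega$ is convex, and (\ref{bound}) follows.

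If equality holds, then $u$ is a minimizer. So it solves
\begin{equation}\label{ELN}
\Delta u=W'(u)+\lambda v+\text{const},\qquad-\Delta v=u,
\end{equation}
with Neumann conditions if there is a boundary. By elliptic regularity, $u$ and $v$ are smooth up to the boundary and analytic in $\Omega$. The identity above gives $\cD=0$ a.e., and in particular $\nabla v\not\equiv0$. Lemma \ref{ident} now gives (\ref{lam}). Conversely, on a torus a function (\ref{lam}) has average energy $e$ by (\ref{1D}).\qed

\section{Proof of Theorem \ref{bulk}}\label{pf2}

After rescaling, $u$ minimizes $E$ on $\Omega'=\e^{-1}\Omega$, with $\lambda=\Lambda$. Choose $0\leq\chi\leq1$, with derivatives up to second order bounded independently of $\e$, which vanishes within distance $1$ of $\partial\Omega'$ and equals $1$ beyond distance $2$. On a torus take $\chi=1$.

{\bf 1.} Let $\bar v$ be periodic with $-\bar v''=U$, and let $J=\chi\,\bar v'(x_1)e_1$. On a torus we use here the corresponding cutoff for a fundamental cell. The function $-\dv J$ has zero mean, and the gradient of its potential has $L^2$ norm at most $\|J\|_{L^2}$. Comparing with it gives
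$$E(u)\leq e|\Omega'|+C\e^{1-N}.$$
By (C1), $|X|\leq C(|\nabla v|+|D^2v|)$. Interior elliptic estimates and the energy bound then give $\|X\|_{L^2(\operatorname{supp}\chi)}\leq C\e^{-N/2}$. We multiply (\ref{id}) by $\chi$ and integrate. Since the energy density is nonnegative,
$$0\leq\int\chi\cD\leq E(u)-e|\Omega'|+C\e^{\frac12-N}\leq C\e^{\frac12-N}.$$
This proves the convergence of the energy. It also shows that the average of $\chi\cD$ tends to zero.

{\bf 2.} Suppose that, along a sequence $\e\to0$, the distance in the theorem is at least $\eta>0$ on a fixed positive fraction of $\Omega'$. By Fubini's theorem and Chebyshev's inequality, we can choose such points, translated to the origin, with the following properties. The energy in the ball $\{|x|<3R\}$ stays bounded, and the integral of $\cD$ over this ball tends to zero.

Absorb the constant in (\ref{ELN}) into $v$. Testing (\ref{ELN}) with a fixed function bounds the local mean of $v$, so $u$ and $v$ are bounded in $H^1$. The system is subcritical for $N\leq3$. Hence a subsequence converges in $C^2(\{|x|<2R\})$ to an analytic solution.

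By (C3), the limit cannot have $\nabla v\equiv0$. On $\{t>0\}$ the expression for $\cD$ is lower semicontinuous in $(u,\nabla u,\nabla v,D^2v)$, if on the edges in (C1) we take the least of its values. So Fatou's lemma gives $\cD=0$ a.e.\ on $\{t>0\}$ for the limit. By Lemma \ref{ident} the limit is $U(\nu\cdot x+c)$, which contradicts the choice of the points.\qed

\end{document}
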